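\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem*{theorem}{Theorem}
\newtheorem*{proposition}{Proposition}
\newtheorem*{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\IC}{\mathbb C}
\newcommand{\IQ}{\mathbb Q}
\newcommand{\IR}{\mathbb R}
\newcommand{\IZ}{\mathbb Z}
\newcommand{\bfI}{\mathbf I}
\newcommand{\hI}{\widehat{\mathbf I}}
\newcommand{\ii}{\mathrm i}
\newcommand{\A}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\X}{\mathcal X}
\newcommand{\se}{\mathsf e}
\newcommand{\sff}{\mathsf f}
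\newcommand{\sM}{\mathsf M}
\newcommand{\sG}{\mathsf\Gamma}
\newcommand{\wts}{\widetilde s}
\newcommand{\ub}{\underline b}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Res}{\operatorname*{Res}}

\begin{document}

\title[Monodromy of the trigonometric Casimir connection]
{The monodromy of the trigonometric Casimir connection of a simple Lie algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\g$ be a complex simple Lie algebra, $\hbar$ a nonzero complex number
and $V$ a finite--dimensional module over the Yangian $Y_\hbar(\g)$. We show
that the quantum loop algebra $U_q(L\g)$, $q=e^{\pi\ii\hbar}$, acts on the flat
sections of the trigonometric Casimir connection with values in $V$, and that
its quantum Weyl group operators are the monodromy of the connection. This
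proves a conjecture of Toledano Laredo. No genericity of $V$ or $\hbar$ is
required: at roots of unity, it is Lusztig's form with divided powers which acts.
When $\hbar$ is irrational and $V$ is non--congruent, the module obtained is
the one attached to $V$ by Gautam and Toledano Laredo.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{}

Let $\g$ be a complex simple Lie algebra with Cartan subalgebra $\h$, positive
roots $\Phi_+$ and Weyl group $W$, and let $Y_\hbar(\g)$ be its Yangian. In
\cite{TL1}, Toledano Laredo attached to a finite--dimensional
$Y_\hbar(\g)$--module $V$ the \emph{trigonometric Casimir connection}
\begin{equation}\label{eq:nabla}
\nabla=d-\theta(dx)+\frac{\hbar}{2}\sum_{\alpha\in\Phi_+}
\frac{d\alpha}{e^\alpha-1}\,\kappa_\alpha
\end{equation}
Here $x\in\h$, $\kappa_\alpha$ is the truncated Casimir operator of the root
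$\alpha$, and the linear map $\theta:\h\to Y_\hbar(\g)$ is built from the
commuting loop generators of degree one. Our normalisation is compared with
that of \cite{TL1} in \S\ref{ss:pencil}.

The main theorem of \cite{TL1} states that $\nabla$ is flat and
$W$--equivariant. Its flat sections therefore carry a representation of the
affine braid group $\widehat B$. It is conjectured in \cite[\S4.4]{TL1} that
this representation is given by the quantum Weyl group operators of the quantum
loop algebra $U_q(L\g)$. The aim of this paper is to prove that conjecture.

\subsection{}

Gautam and Toledano Laredo proved the conjecture for tensor products of
evaluation modules of $\fsl_2$ and $\mathfrak{gl}_2$, with $\hbar$ formal, and
pointed out that their argument extends to such modules in type $\mathsf A$
\cite{GTL2}. For $\hbar\notin\IQ$, they also constructed a functor $\sG$ from
the so--called non--congruent $Y_\hbar(\g)$--modules to $U_q(L\g)$--modules
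\cite{GTL3}, which gives the conjecture a precise form for such $\hbar$.
A proof by them for general $\g$ is described as forthcoming in \cite{EV}; to
our knowledge it has not appeared. Results of Smirnov and Zhu for quiver
varieties of affine type $\mathsf A$ are reviewed in \cite[\S1.2]{Zh}, where the
general problem is stated as a conjecture.

For the rational Casimir connection, the analogous statement is known for
formal $\hbar$ \cite{TL2,TL3,ATL}. A related question at roots of unity is
studied in \cite{FS}.

\subsection{}

For $q\in\IC^\times$, let $U_q(L\g)$ be the specialisation of Lusztig's integral
form of the quantum loop algebra. This is the usual algebra unless $q$ is a root
of unity. Let $\cS(V)$ be the space of flat sections of $\nabla$ over the
fundamental alcove. Our main result is the following.

\begin{theorem}\label{th:main}
Let $\hbar\in\IC^\times$, $q=e^{\pi\ii\hbar}$, and let $V$ be any
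finite--dimensional $Y_\hbar(\g)$--module.
\begin{enumerate}
\item $U_q(L\g)$ acts on $\cS(V)$, naturally in $V$. The resulting functor
$\cS$ is exact, faithful, and preserves the dimensions of weight spaces.
\item The monodromy action of $\widehat B$ on $\cS(V)$ is equal to its quantum
Weyl group action.
\item If $\hbar\notin\IQ$ and $V$ is non--congruent, there is a natural
isomorphism of $U_q(L\g)$--modules $\sG(V)\cong\cS(V)$.
\end{enumerate}
\end{theorem}

The module $V$ need not be irreducible, and $\nabla$ may be resonant. The
theorem also extends $\sG$ to all finite--dimensional modules and to rational
$\hbar$. Since $\sG$ is essentially surjective, it implies that for
$\hbar\notin\IQ$ the quantum Weyl group action on every finite--dimensional
$U_q(L\g)$--module of type 1 is the monodromy of a connection
\eqref{eq:nabla}.

\subsection{}

The action in (1) is defined one wall at a time. The asymptotics of flat
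sections along a wall of the alcove make $\cS(V)$ into an $\fsl_2$--module. We
deform it to a $U_q\fsl_2$--module by an explicit formula in Gamma functions,
and (2) then holds by a direct computation. Two things remain to be proved.
The first is that the actions attached to the different walls satisfy the
relations of $U_q(L\g)$. We obtain this by computing them in the large volume
limit, where they become the operators defining $\sG(V)$. The second is that
they extend to rational $\hbar$, where the asymptotic expansions have poles.

Some of the ingredients have precedents. The reduction to rank one in the
large volume limit is the method used by Cherednik for the affine KZ connection
\cite{Ch}. In the rational case, quantum groups varying horizontally for the
Casimir connection are obtained from Stokes data in \cite{TL3,TLX,Xu}.
Deformation formulae in Gamma functions similar to \eqref{eq:ef} occur in
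\cite{AG,Xu}.

\subsection{}

The paper is organised as follows.

Section \ref{se:algebras} collects the results on Yangians and quantum loop
algebras which we use.

In Section \ref{se:walls}, we define the operators attached to the walls, and
show that they describe the monodromy (Proposition \ref{pr:local}).

Section \ref{se:large} reduces their computation in the large volume limit to
$\g=\fsl_2$. That case is treated in Section \ref{se:sl2}, with the help of
the connection for $\fsl_3$ (Theorem \ref{th:sl2}).

In Section \ref{se:small}, we deduce the relations of $U_q(L\g)$ when the
connection is scaled by a small parameter (Theorem \ref{th:small}).

In Section \ref{se:res}, we show that the generators and their divided powers
are entire in that parameter (Theorem \ref{th:entire}), and complete the proof
of Theorem \ref{th:main}.

Section \ref{se:cor} deduces the conjecture for formal $\hbar$, and its
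analogue for the rational Casimir connection for all numerical values of $\hbar$.

The appendix, Section \ref{se:app}, contains two lemmas on induced modules
over the Yangian.

\section{Yangians and quantum loop algebras}\label{se:algebras}

\subsection{Notation}

Let $\alpha_i$, $h_i$, $\lambda_i$, $i\in\bfI$, be the simple roots, simple
coroots and fundamental coweights of $\g$, and $a_{ij}=\alpha_j(h_i)$.
Normalise the invariant form so that the $d_i=(\alpha_i,\alpha_i)/2$ are coprime
positive integers. Set $\hI=\bfI\sqcup\{0\}$, let $\alpha_0\in\h^*$ be the lowest
root, and define $h_0,d_0$ accordingly. For each root $\alpha$, let
$\fsl_2^\alpha$ be spanned by a standard triple $e_\alpha,f_\alpha,\alpha^\vee$,
and put $\kappa_\alpha=\frac{(\alpha,\alpha)}2(e_\alpha f_\alpha+f_\alpha e_\alpha)$.
We write $\kappa_i=\kappa_{\alpha_i}$ and $\rho^\vee=\sum_i\lambda_i$.

\subsection{The Yangian}\label{ss:Y}

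Fix $\hbar\in\IC^\times$. Let $Y=Y_\hbar(\g)$ be given by Drinfeld's generators
$\xi_{i,r},x^\pm_{i,r}$, $i\in\bfI$, $r\geq0$, denoted by $T_{i,r},X^\pm_{i,r}$ in
\cite[\S3.2]{TL1}. It contains $\g$, with $h_i=\xi_{i,0}/d_i$,
$e_i=x^+_{i,0}/\sqrt{d_i}$ and $f_i=x^-_{i,0}/\sqrt{d_i}$. It is filtered by the
degree $r$, and $\gr Y=U(\g[s])$ by the PBW theorem \cite{Le}. Rescaling the
generators with index $i$ in the same way gives a homomorphism
$Y_{d_i\hbar}(\fsl_2)\to Y$.

Define $\theta:\h\to Y$ by $\theta(\xi_{i,0})=\xi_{i,1}-\frac\hbar2\xi_{i,0}^2$.
The elements $\theta(\lambda)$ commute with all $\xi_{i,r}$, and
\begin{equation}\label{eq:theta}
[\theta(\lambda),x^\pm_{i,r}]=\pm\alpha_i(\lambda)\,x^\pm_{i,r+1}
\end{equation}
The map $J(\lambda)=\theta(\lambda)+\frac\hbar4\sum_{\alpha\in\Phi_+}
\alpha(\lambda)\kappa_\alpha$ extends to a $\g$--equivariant map $J:\g\to Y$
\cite[\S3.3]{TL1}.

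On a finite--dimensional module $V$, the series
$$\xi_i(u)=1+\hbar\sum_{r\geq0}\xi_{i,r}u^{-r-1},\qquad
x^\pm_i(u)=\hbar\sum_{r\geq0}x^\pm_{i,r}u^{-r-1}$$
are rational functions \cite{GTL3}. Let $\Sigma_i\subset\IC$ be the set of their
poles. We call $V$ \emph{non--congruent} if, for each $i$, no two elements of
$\Sigma_i$ differ by a nonzero integer.

\subsection{The pencil of connections}\label{ss:pencil}

Consider the $Y$--valued one--form on $\h$
\begin{equation}\label{eq:omega}
\omega=\theta(dx)-\frac\hbar2\sum_{\alpha\in\Phi_+}\frac{d\alpha}{e^\alpha-1}\kappa_\alpha
=J(dx)-\frac\hbar4\sum_{\alpha\in\Phi_+}\frac{e^\alpha+1}{e^\alpha-1}\,d\alpha\,\kappa_\alpha
\end{equation}
By \cite[Thm. and Rem. 3.8]{TL1}, $\nabla_t=d-t\omega$ is flat and
$W$--equivariant for all $t\in\IC$. The connection \eqref{eq:nabla} is
$\nabla_1$, and that of \cite[\S1.3]{TL1} is $\nabla_{-2}$.

Multiplying the generators of degree $r$ by $t^r$ turns a $Y$--module $V$ into a
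$Y_{t\hbar}(\g)$--module $V_t$, and $\nabla_t$ on $V$ is $\nabla_1$ on $V_t$.
Thus Theorem \ref{th:main} covers all $t\neq0$. We keep $\hbar$ fixed, let $t$
vary, and from now on set
$$q=e^{\pi\ii t\hbar},\qquad q_i=q^{d_i},\qquad q^X=e^{\pi\ii t\hbar X}$$
The phrase \emph{for small $t$} refers to a neighbourhood of $0$ depending on $V$.

\subsection{Affine braid groups}\label{ss:braid}

The \emph{affine roots} are the functions $\alpha+2\pi\ii n$, with $\alpha$ a
root and $n\in\IZ$. Their zero sets are the \emph{walls}. Put $a_i=\alpha_i$ for
$i\in\bfI$ and $a_0=\alpha_0+2\pi\ii$. The fundamental alcove is
$$\A=\{x\in\h\mid a_i(x)\in\ii\IR_{>0}\text{ for all }i\in\hI\}$$
The extended affine Weyl group $W^e=W\ltimes P^\vee$ acts on $\h$, a coweight
$\lambda$ acting as the translation by $2\pi\ii\lambda$. Its braid group $B^e$
has generators $T_y$, $y\in W^e$, with $T_yT_{y'}=T_{yy'}$ when lengths add. It is
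generated by the $T_i=T_{s_i}$ and $T_{\lambda_i}$ with $i\in\bfI$. The affine
braid group $\widehat B$ is the subgroup generated by the $T_i$ with $i\in\hI$.

\subsection{The quantum loop algebra}\label{ss:U}

Let $\mathbf U$ be the quantum loop algebra of $\g$ over the field of rational
functions of $q$, with Chevalley generators $E_i,F_i,K_i^{\pm1}$, $i\in\hI$.
Lusztig's integral form is the $\IC[q^{\pm1}]$--subalgebra generated by the
$K_i^{\pm1}$ and the divided powers $E_i^{(r)},F_i^{(r)}$. Our modules have a
weight decomposition, with $K_i$ acting as $q_i^{h_i}$. The quantum Weyl group
action of $T_i$ on a vector $v$ of weight $\mu$ is, as in \cite[\S4.3]{TL1},
$$\overline S_i\,v=\sum_{a-b+c=-\mu(h_i)}(-1)^bq_i^{b-ac}E_i^{(a)}F_i^{(b)}E_i^{(c)}v$$

The group $B^e$ acts on $\mathbf U$ and on its integral form, with $T_i$ acting
by Lusztig's automorphism $T''_{i,1}$. A \emph{sign automorphism} of $\mathbf U$
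multiplies $E_i$ and $F_i$ by the same sign $\epsilon_i$, for each $i\in\hI$.
These form a group normalised by $B^e$. We use the following facts from
\cite{Lu,Be}, with the conventions of \cite{BCP}.
\begin{enumerate}
\item[(B1)] $\overline S_iu=T_i(u)\overline S_i$ on finite--dimensional modules.
\item[(B2)] If $y(a_i)=a_j$, then $T_y(E_i)=E_j$ and $T_y(F_i)=F_j$.
\item[(B3)] The loop generators $\X^\pm_{i,k}$, $i\in\bfI$, $k\in\IZ$, lie in the
integral form, with $\X^+_{i,0}=E_i$ and $\X^-_{i,0}=F_i$. Up to a sign
automorphism, $T_{\lambda_j}$ is the automorphism
$\X^\pm_{i,k}\mapsto\X^\pm_{i,k\mp\delta_{ij}}$.
\end{enumerate}

\subsection{The functor $\sG$}\label{ss:Gamma}

For a finite--dimensional $Y$--module $V$, set
\begin{align}
g_i^\pm(u)&=\lim_{N\to\infty}N^{\mp t\hbar\xi_{i,0}}\prod_{n=1}^N\xi_i(u\pm n/t)\nonumber\\
\X^\pm_{i,k}&=\frac{\Gamma(1+d_it\hbar)}{\hbar\sqrt{d_i}}\sum_{b\in\Sigma_i}
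\Res_{u=b}\,e^{2\pi\ii ktu}g_i^\pm(u)\,x_i^\pm(u)\label{eq:X}
\end{align}
These operators are meromorphic in $t$. They are holomorphic at $t=0$, and at
any $t$ such that $t\hbar\notin\IQ$ and $V_t$ is non--congruent.

\begin{theorem}[\cite{GTL3}]
If $t\hbar\notin\IQ$ and $V_t$ is non--congruent, the operators \eqref{eq:X}
define a $U_q(L\g)$--module $\sG(V_t)$ on the vector space $V$. The generating
series of the commuting loop generators acts by the rational function
$K_i(z)=g_i^+(u)\xi_i(u)g_i^-(u)$ of $z=e^{2\pi\ii tu}$. Every
finite--dimensional $U_q(L\g)$--module of type 1 arises in this way.
\end{theorem}

The Taylor coefficients of $K_i(z)$ at $z=\infty$ are $K_i$ and the commutators
$(q_i-q_i^{-1})[\X^+_{i,k},\X^-_{i,0}]$, $k\geq1$. Note also that $V_t$ is
non--congruent for small $t$, and that by \eqref{eq:theta}
\begin{equation}\label{eq:shift}
\Ad\bigl(e^{-2\pi\ii t\theta(\lambda_j)}\bigr)\X^\pm_{i,k}=\X^\pm_{i,k\mp\delta_{ij}}
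\end{equation}

\section{The connection near a wall}\label{se:walls}

Let $V$ be a finite--dimensional $Y$--module, and $\cS_t(V)$ the space of flat
sections of $\nabla_t$ on $\A$. We identify it with $V$ by evaluation at a fixed
point of $\A$ when discussing dependence on $t$.

\subsection{Monodromy}\label{ss:monodromy}

For $y\in W^e$, choose $x_0\in\A$ and $x_1\in y^{-1}\A$, and consider the path
\begin{equation}\label{eq:path}
x_0+\zeta(x_1-x_0)
\end{equation}
where $\zeta$ goes from $0$ to $1$ through the upper half--plane. It avoids the
walls, and its homotopy class is independent of the choices. Assigning it to
$T_y$ associates a class of paths from $\A$ to $y^{-1}\A$ to every $b\in B^e$
lying over $y$ \cite{vdL}.

Let $H$ be the maximal torus of the simply--connected group of $\g$. If
$n\in N(H)$ lifts the linear part of $y$, set
$$(\sM(b,n)\psi)(x)=n\,\psi(y^{-1}x),\qquad\psi\in\cS_t(V)$$
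where $\psi$ is continued along the path of $b$. The operator $\sM(b,n)$ is
entire in $t$, and $\sM(b,n)\sM(b',n')=\sM(bb',nn')$.

Choose root vectors $e_0\in\g_{\alpha_0}$, $f_0\in\g_{-\alpha_0}$ with
$[e_0,f_0]=h_0$. For $i\in\hI$, put $\wts_i=\exp(e_i)\exp(-f_i)\exp(e_i)$. These
elements satisfy the braid relations \cite[Prop. 8.9]{TL1}, and the
\emph{monodromy action} of $\widehat B$ is $T_i\mapsto\sM(T_i,\wts_i)$.

Parts (1) and (2) of Theorem \ref{th:main} hold for any $e_0$, since rescaling
$e_0,f_0$ only rescales the operators $E_0,F_0$ defined below. For (3), we use the
vector specified in \S\ref{ss:node}. For that choice, $\wts_0$ lies in the Tits
extension of $W$, as in \cite[\S4.1]{TL1}.

\subsection{Asymptotics along a wall}\label{ss:wall}

Fix an affine root $a$ with linear part $\alpha$, and put $\kappa=\kappa_\alpha$.
Write $x=p+a\alpha^\vee/2$, where $p$ lies on the wall $a=0$. If $p$ lies on no
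other wall, then
$$\omega=\Bigl(-\frac{\hbar\kappa}{2a}+\sum_{k\geq0}A_k(p)a^k\Bigr)da+B,
\qquad B=\sum_{k\geq0}B_k(p)a^k$$
where the $B_k$ are one--forms on the wall. Define $G=\sum_{N\geq0}G_N(p)a^N$ by
$G_0=1$ and
\begin{equation}\label{eq:G}
\Bigl(N+\frac{t\hbar}2\ad\kappa\Bigr)G_N=t\sum_{k<N}A_kG_{N-1-k}
\end{equation}
This is possible unless $t$ belongs to a discrete subset of
$\hbar^{-1}\IQ^\times$, whose elements we call \emph{resonant}. By the theory of
regular singular points, $G$ converges for small $a$, locally uniformly in $p$
and in non--resonant $t$.

\begin{lemma}\label{le:wall}
The form $B_0$ commutes with $\fsl_2^\alpha$. If $t$ is not resonant, the flat
sections of $\nabla_t$ near $p$ are the functions
\begin{equation}\label{eq:local}
\psi=G(p,a)\,a^{-t\hbar\kappa/2}\varphi(p),\qquad\text{where}\quad d\varphi=tB_0\varphi
\end{equation}
\end{lemma}

\begin{proof}
Use the second expression in \eqref{eq:omega}. If $\alpha(\lambda)=0$, then
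$J(\lambda)$ commutes with $\fsl_2^\alpha$. On the wall, the coefficient of
$\kappa_\beta$ depends only on the $\alpha$--string through $\beta$. The root
spaces of a string and of its negative form dual $\fsl_2^\alpha$--modules, so
the sum of the $\kappa_\beta$ over a string commutes with $\fsl_2^\alpha$. This
proves the first claim.

By \eqref{eq:G}, $Ga^{-t\hbar\kappa/2}$ is flat in the direction of $a$. Let $d'$
be the differential in $p$. By flatness and $[B_0,\kappa]=0$, the coefficients of
$d'G-tBG+tGB_0$ also satisfy \eqref{eq:G}. Its constant term is zero, so
\begin{equation}\label{eq:tangent}
d'G=t(BG-GB_0)
\end{equation}
which proves the second claim.
\end{proof}

Since \eqref{eq:G} has a unique solution, $G$ is equivariant under the
symmetries of $\omega$. In particular, if $\wts\in N(H)$ lifts the reflection
$s_\alpha$, then
\begin{equation}\label{eq:parity}
\wts\,G(p,-a)\,\wts^{-1}=G(p,a)
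\end{equation}

\subsection{A deformation of $\fsl_2$--modules}\label{ss:ef}

Let $L_m$ be the irreducible $\fsl_2$--module of highest weight $m$, with basis
$v_j=f^jv_0/j!$, $0\leq j\leq m$. For $\eta\in\IC$, define
\begin{equation}\label{eq:ef}
\begin{aligned}
\se\,v_j&=\frac{\Gamma(1+\eta)\Gamma(1-\eta)}{\Gamma(1+(m-j+1)\eta)\,\Gamma(1-j\eta)}\;e\,v_j\\
\sff\,v_{j-1}&=\frac{\Gamma(1+\eta)\Gamma(1-\eta)}{\Gamma(1-(m-j+1)\eta)\,\Gamma(1+j\eta)}\;f\,v_{j-1}
\end{aligned}
\end{equation}
This defines natural operators on all sums of finite--dimensional
$\fsl_2$--modules, and $\sff=-\wts\,\se\,\wts^{-1}$. For $i\in\hI$, let
$\se_i,\sff_i$ be the operators attached to $(e_i,f_i,h_i)$ and $\eta=d_it\hbar$.

\begin{definition}
Let $i\in\hI$. Write flat sections near the face $a_i=0$ of $\A$ in the form
\eqref{eq:local}, with $a=a_i$ and $\arg a=\pi/2$. The operators $E_i,F_i$ on
$\cS_t(V)$ are given by
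$$E_i:\varphi\mapsto q_i^{1/2}\se_i\varphi,\qquad F_i:\varphi\mapsto q_i^{-1/2}\sff_i\varphi$$
\end{definition}

They are well defined by Lemma \ref{le:wall}, natural in $V$, of weights
$\pm\alpha_i$, and holomorphic in $t$ off a discrete subset of $\hbar^{-1}\IQ^\times$.

\subsection{}

\begin{proposition}\label{pr:local}
If $t\hbar\notin\IQ$, the operators $E_i,F_i$ and $K_i=q_i^{h_i}$ satisfy the
relations of $U_{q_i}\fsl_2$, and $\sM(T_i,\wts_i)=\overline S_i$.
\end{proposition}

\begin{proof}
On $L_m$, set $w_j=c_jv_j$ with
$$c_j=\prod_{l=1}^j\frac{\Gamma(1-l\eta)}{\Gamma(1-(m-l+1)\eta)}=c_{m-j}$$
Since $\Gamma(1+z)\Gamma(1-z)=\pi z/\sin\pi z$, we get
$\se w_j=[m-j+1]_{q_i}w_{j-1}$ and $\sff w_{j-1}=[j]_{q_i}w_j$. This is the
standard $U_{q_i}\fsl_2$--module. By \cite[5.2.2]{Lu}, its quantum Weyl group
operator is
$$w_j\mapsto(-1)^{m-j}q_i^{(m-j)(j+1)}w_{m-j}$$
Now $\wts_iv_j=(-1)^{m-j}v_{m-j}$ and $c_j=c_{m-j}$, so this operator equals
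$\wts_i\,q^{\kappa_i/2}q_i^{h_i/2}$. The pair $(q_i^{1/2}\se_i,q_i^{-1/2}\sff_i)$
is the conjugate of $(\se_i,\sff_i)$ by $q_i^{h_i/4}$. Hence $\overline S_i$ acts
on $\varphi$ by $\wts_i\,q^{\kappa_i/2}$.

The path of $T_i$ takes $a$ to $e^{-\pi\ii}a$ and fixes $p$. By
\eqref{eq:parity}, $\sM(T_i,\wts_i)$ also acts on $\varphi$ by
$\wts_i\,q^{\kappa_i/2}$.
\end{proof}

\subsection{}

The following is the counterpart of (B2).

\begin{lemma}\label{le:transport}
Suppose that $y(a_i)=a_j$, and that $n\in N(H)$ lifts the linear part of $y$ and
satisfies $\Ad(n)e_i=ce_j$. Then conjugation by $\sM(T_y,n)$ maps $E_i$ to $cE_j$
and $F_i$ to $c^{-1}F_j$.
\end{lemma}

\begin{proof}
The alcoves $\A$ and $y^{-1}\A$ both have a face on the wall $a_i=0$, and lie on
the same side of it. Choose $p_0,p_1$ in the interiors of these faces. The path
$p_0+\zeta(p_1-p_0)$ meets no other wall. Its translate by $\ii\epsilon h_i/2$,
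for small $\epsilon>0$, is of the form \eqref{eq:path}, and $a_i$ is constant on it.
Continuation along it preserves the form \eqref{eq:local}, and acts on $\varphi$ by
parallel transport for $d-tB_0$, which commutes with $\se_i,\sff_i$. The claim now
follows from the equivariance of $G$.
\end{proof}

\section{The large volume limit}\label{se:large}

\subsection{The canonical solution}\label{ss:Psi}

In the coordinates $z_j=e^{-\alpha_j}$, $j\in\bfI$, we have
$\omega=\theta(dx)+\sum_{\beta>0}\omega_\beta z^\beta$ on the unit polydisc, where
$\beta$ ranges over the positive cone of the root lattice. For $t$ off a discrete
subset of $\IC^\times$, there is therefore a unique fundamental solution
$$\Psi=\cH(z)\,e^{t\theta(x)},\qquad\cH=1+\sum_{\beta>0}\cH_\beta z^\beta$$
with $\cH$ holomorphic on the polydisc. Its coefficients are determined by
\begin{equation}\label{eq:H}
\bigl(\beta(\rho^\vee)+t\ad\theta(\rho^\vee)\bigr)\cH_\beta
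=-t\sum_{0<\beta'\leq\beta}\omega_{\beta'}(\rho^\vee)\cH_{\beta-\beta'}
\end{equation}

The alcove lies in the boundary of the tube $\{\operatorname{Re}\alpha_j>0,\ j\in\bfI\}$,
so $\Psi$ defines an isomorphism $V\to\cS_t(V)$. The path of $T_{\lambda_j}$, with
$x_1=x_0-2\pi\ii\lambda_j$, stays in the closure of the tube. Hence
\begin{equation}\label{eq:lattice}
\sM(T_{\lambda_j},1)\,\Psi=\Psi\,e^{-2\pi\ii t\theta(\lambda_j)}
\end{equation}

\subsection{A connection matrix}\label{ss:C}

For matrices $U,P$ close to zero, the equation
$$\frac{d\Xi}{da}=\Bigl(U-\frac P{e^a-1}\Bigr)\Xi,\qquad a>0$$
has unique solutions $\Xi_0=(1+O(a))a^{-P}$ and $\Xi_\infty=(1+O(e^{-a}))e^{aU}$,
where the first factors are holomorphic in $a$ and $e^{-a}$ respectively. Define
$C(U,P)$ by $\Xi_\infty=\Xi_0\,C(U,P)$. In the variable $e^{-a}$, this is Drinfeld's
KZ associator. In particular, $C$ is a convergent series in the non--commuting
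variables $U,P$. It does not change if one adds to $U$ or $P$ a matrix which
commutes with both.

\subsection{Reduction to rank one}\label{ss:reduction}

Let $i\in\bfI$, and use the notation of \S\ref{ss:wall} for $a=\alpha_i$. From now
on, $z_j=e^{-\alpha_j(p)}$, $j\neq i$, also denote coordinates on the wall. The
$A_k$, and the values of the $B_k$ on constant vector fields, are holomorphic at
$z=0$. At that point, $B=\theta(dp)$ and the $A_k$ are those of
$Y_{d_i\hbar}(\fsl_2)$. For small $t$, let $\Psi_i(p)$ be the solution of
$d\Psi_i=tB_0\Psi_i$ such that $\Psi_ie^{-t\theta(p)}$ is holomorphic at $z=0$
with value $1$. By uniqueness, it commutes with $\fsl_2^{\alpha_i}$.

\begin{proposition}\label{pr:reduction}
Let $t$ be small and $C_i=C(t\theta(h_i)/2,\,t\hbar\kappa_i/2)$. Then
$$\Psi=G\,a^{-t\hbar\kappa_i/2}\,\Psi_i(p)\,C_i$$
Consequently, $\Psi^{-1}E_i\Psi=q_i^{1/2}C_i^{-1}\se_iC_i$ and
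$\Psi^{-1}F_i\Psi=q_i^{-1/2}C_i^{-1}\sff_iC_i$.
\end{proposition}

\begin{proof}
Write $\Psi=Ga^{-t\hbar\kappa_i/2}\varphi(p)$ and fix a small $a>0$. Both
$Ga^{-t\hbar\kappa_i/2}$ and $\Psi e^{-t\theta(p)}$ are holomorphic at $z=0$, with
values $\Xi_0(a)$ and $\Xi_\infty(a)$. Thus $\varphi e^{-t\theta(p)}$ is holomorphic
there, with value $C_i$. Since $C_i$ commutes with $\theta(p)$, it follows that
$\varphi=\Psi_iC_i$. This identity continues to the face of $\A$, with $\arg a$
going from $0$ to $\pi/2$.
\end{proof}

\section{The case of $\fsl_2$}\label{se:sl2}

\subsection{}

In this section, $\g=\fsl_2$ and we drop the index $i$.

\begin{theorem}\label{th:sl2}
For any finite--dimensional $Y$--module and small $t$,
$$C\,\X_0^+\,C^{-1}=\se\qquad\text{and}\qquad C\,\X_0^-\,C^{-1}=\sff$$
\end{theorem}

We first prove the identity for $\se$ on generic tensor products of
two--dimensional modules (\S\ref{ss:tensor}--\S\ref{ss:zero}), and conclude in
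\S\ref{ss:endsl2}.

\subsection{A rank one perturbation}

For a square matrix $U$ with eigenvalues $u_r$, and $P$ such that $U+P$ has
eigenvalues $u'_r$, put
$$\Lambda_{U,P}(s)=\prod_r\frac{\Gamma(1+s-u_r)}{\Gamma(1+s-u_r')}$$

\begin{lemma}\label{le:Mellin}
Let $U$ and $P=w\otimes w^*$ be close to zero, and let $\tau=w^*(w)$. Then
\begin{align*}
C(U,P)^{-1}w&=\Gamma(1-\tau)\,\Lambda_{U,P}(U)\,w\\
w^*\,C(-U,P)&=\Gamma(1+\tau)\,w^*\Lambda_{U,-P}(U)
\end{align*}
\end{lemma}

\begin{proof}
The second identity follows from the first by transposition, since
$C(-U,P)^T=C(U^T,-P^T)^{-1}$. By analyticity, we may assume that
$\operatorname{Re}\tau<0$. The function $\phi=\Xi_0w=a^{-\tau}(w+O(a))$ then
vanishes at $0$. Set
$$\chi(a)=\frac{w^*(\phi(a))}{e^a-1},\qquad L(s)=-\int_0^\infty e^{-sa}\chi(a)\,da$$
The integral converges for $\operatorname{Re}s>-1/2$. Since $\phi'=U\phi-\chi w$,
the Laplace transform of $\phi$ is $L(s)(s-U)^{-1}w$. Applying $w^*$ gives, for
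large $s$,
$$L(s-1)=\bigl(1-w^*(s-U)^{-1}w\bigr)L(s)=\frac{\det(s-U-P)}{\det(s-U)}\,L(s)$$
The function $\Lambda_{U,P}$ satisfies the same equation. As $s\to+\infty$, we have
$\Lambda_{U,P}\sim s^\tau$ and $L\sim-\tau\Gamma(-\tau)s^\tau$. Therefore
$L=\Gamma(1-\tau)\Lambda_{U,P}$. Finally,
$$C(U,P)^{-1}w=\lim_{a\to\infty}e^{-aU}\phi(a)
=-\int_0^\infty\chi(a)e^{-aU}w\,da=L(U)w\qedhere$$
\end{proof}

\subsection{Tensor products}\label{ss:tensor}

For $b\in\IC$, the vector representation of $\fsl_N$ is a module over
$Y_\hbar(\fsl_N)$, with $J(x)=bx$. Take the tensor product of $n$ such modules,
with parameters $\ub=(b_1,\ldots,b_n)$. Let $e_{ij}$ be the elementary matrices, and
$$D_i=\sum_pb_pe_{ii}^{(p)},\qquad r_{ij}=\sum_{p<p'}e_{ij}^{(p)}e_{ji}^{(p')}$$
By the coproduct formula \cite[\S6.1]{TL1}, the following hold up to operators
which are scalar on each weight space:
\begin{equation}\label{eq:tensor}
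\theta(\operatorname{diag}(\epsilon_i))=\sum_i\epsilon_iD_i-\hbar\sum_{i<j}(\epsilon_i-\epsilon_j)r_{ji},
\qquad\tfrac12\kappa_{\alpha_{ij}}=r_{ij}+r_{ji}
\end{equation}
Here $\alpha_{ij}$ is the root of $e_{ij}$. Given any total order $\prec$ on
$\{1,\ldots,N\}$, the $r_{ji}$ with $i\prec j$ are strictly triangular for the
corresponding lexicographic order on the tensor basis.

Let $V=V(\ub)$ be the module obtained for $N=2$. We label the basis of $\IC^2$ by
$1$ and $3$, so that $V\subset(\IC^3)^{\otimes n}$, $e=e_{13}$ and $f=e_{31}$. Up to
constants independent of the weight,
\begin{equation}\label{eq:onV}
\theta(h)/2=D_1-\hbar r_{31},\qquad\kappa/2=\Omega:=r_{13}+r_{31}
\end{equation}

Assume that the sums $b_I=\sum_{p\in I}b_p$, $I\subset\{1,\ldots,n\}$, are distinct.
Then $D_1-\hbar r_{31}$ has an eigenbasis $v_I$ with eigenvalues $b_I$. We write
$\langle I'|X|I\rangle$ for matrix entries in this basis. The operator $\xi(u)$
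commutes with $\theta(h)$, and is triangular in the tensor basis with diagonal
part $\xi(u)^{\otimes n}$ \cite{Kn}. Hence
\begin{equation}\label{eq:xi}
\xi(u)v_I=\prod_{p\in I}\frac{u-b_p+\hbar}{u-b_p}\prod_{p\notin I}\frac{u-b_p-\hbar}{u-b_p}\;v_I
\end{equation}

Fix $k,l\geq0$ with $k+l+1=n$. Let $V_-$, $M$, $V_+$ be the weight spaces of
$(\IC^3)^{\otimes n}$ of weights $(k,0,l+1)$, $(k,1,l)$, $(k+1,0,l)$. Thus $V_\pm$ are
consecutive weight spaces of $V$. The Chevalley generators of $\fsl_3$ give maps
$$V_-\underset{f_2}{\overset{e_2}{\rightleftarrows}}M
\underset{f_1}{\overset{e_1}{\rightleftarrows}}V_+$$
such that $e_1e_2=e$ and $f_2e_2=l+1$ on $V_-$, while $f_2f_1=f$ and $e_1f_1=k+1$
on $V_+$. On $M$, put
\begin{align*}
\Theta_1&=D_1-\hbar(r_{21}+r_{31})&P_1&=f_1e_1=r_{12}+r_{21}+1\\
\Theta_2&=D_1+D_2-\hbar(r_{31}+r_{32})&P_2&=e_2f_2=r_{23}+r_{32}+1
\end{align*}
and $U=\Theta_2-\Theta_1$. By \eqref{eq:tensor}, $\Theta_j$ is $\theta(\lambda_j)$ up
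to a scalar, so $\Theta_1,\Theta_2$ commute. By triangularity, their joint spectrum
is simple and consists of the pairs $(b_I,b_{I\cup p})$ with $|I|=k$, $p\notin I$.
On the corresponding line, $U=b_p$.

The operator defined by the formula for $\Theta_1$ commutes with $e_2,f_2$, and
that for $\Theta_2$ commutes with $e_1,f_1$. Both restrict to $D_1-\hbar r_{31}$ on
$V$. Thus $\langle I'|e|I\rangle=0$ unless $I'=I\cup p$ for some $p$. In that case,
$\langle I'|x^+_r|I\rangle=b_p^r\langle I'|e|I\rangle$ by \eqref{eq:theta}. With
$b_{pr}=b_p-b_r$, formulae \eqref{eq:X} and \eqref{eq:xi} give
\begin{equation}\label{eq:entries}
\langle I'|\X_0^+|I\rangle=\langle I'|e|I\rangle
\prod_{r\in I}\frac{\Gamma(1+tb_{pr})}{\Gamma(1+tb_{pr}+t\hbar)}
\prod_{r\notin I'}\frac{\Gamma(1+tb_{pr})}{\Gamma(1+tb_{pr}-t\hbar)}
\end{equation}

\subsection{An auxiliary flat section}

Until the end of \S\ref{ss:zero}, we absorb $t$ into the parameters, so that
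$t=1$ and $\hbar,\ub$ are small. Set
$$\tau_1=(k+1)\hbar,\qquad\tau_2=(l+1)\hbar,\qquad
\gamma=\frac{\Gamma(1+\tau_1)\Gamma(1-\tau_2)}{\Gamma(1+\hbar)\Gamma(1-\hbar)}$$
Consider the system on $M$ given by
\begin{equation}\label{eq:sl3}
d\phi=\Bigl(\sum_{j=1,2}\Bigl(\Theta_j-\frac{\hbar P_j}{e^{y_j}-1}\Bigr)dy_j
-\frac{\hbar\Omega}{e^x-1}\,dx\Bigr)\phi,\qquad x=y_1+y_2
\end{equation}
By \eqref{eq:tensor}, this is the trigonometric Casimir connection of $\fsl_3$ in
the coordinates $y_j=\alpha_j$, up to a scalar form of the same shape. Such a form
only multiplies solutions by exponentials and powers of the $1-e^{-\alpha}$.
Proposition \ref{pr:reduction} therefore applies to the canonical solution
$\widetilde\Psi$ of \eqref{eq:sl3}. For fixed $x>0$, it gives
$$\varphi_j(x):=\lim_{y_j\to0^+}y_j^{\hbar P_j}\widetilde\Psi=\Psi_j(x)\,C_j$$
Here $\Psi_1,\Psi_2$ are the canonical solutions of the equations in $x$ with
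coefficients
$$\Theta_2-\hbar\frac{P_2+\Omega}{e^x-1}\qquad\text{and}\qquad
\Theta_1-\hbar\frac{P_1+\Omega}{e^x-1}$$
respectively. Since $\Theta_2$ commutes with $P_1$, and $\Theta_1$ with $P_2$,
$$C_1=C(-U,\hbar P_1),\qquad C_2=C(U,\hbar P_2)$$

The sum $r_{23}+r_{32}+\Omega$ commutes with $e_1$, the sum $r_{12}+r_{21}+\Omega$
commutes with $e_2$, and both restrict to $\Omega$ on $V$. Comparing with
\eqref{eq:onV}, we find that $e_1\Psi_1=c(x)\Psi e_1$ and $\Psi_2e_2=c(x)e_2\Psi$.
Here $\Psi$ is the canonical solution for $V$, and the scalar function $c(x)$ is
the same in both identities. Thus
\begin{equation}\label{eq:cE}
\cE(x):=e_1\,\varphi_1(x)\varphi_2(x)^{-1}e_2=\Psi(x)\,\bigl(e_1C_1C_2^{-1}e_2\bigr)\,\Psi(x)^{-1}
\end{equation}
is a flat section of $\operatorname{Hom}(V_-,V_+)$. We compute it at both ends of
the half--line $x>0$.

\subsection{The limit $x\to\infty$}

\begin{lemma}\label{le:infinity}
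On $V_-$, we have $e_1C_1C_2^{-1}e_2=\gamma\,\X_0^+$.
\end{lemma}

\begin{proof}
The eigenspace $M_I$ of $\Theta_1$ with eigenvalue $b_I$ is stable under $U$ and
$P_2$. Since $f_2M_I=\IC v_I$, the restriction of $\hbar P_2$ to it has rank one,
image $\IC e_2v_I$ and trace $\tau_2$. The eigenvalues of $U$ on $M_I$ are the $b_r$,
$r\notin I$. The operators $\Theta_1$ and
$$U+\hbar P_2=D_2+\hbar+\hbar(r_{21}+r_{23})$$
are both triangular for the order $1\prec3\prec2$. So the eigenvalues of
$U+\hbar P_2$ on $M_I$ are the $b_r+\hbar$, $r\notin I$.

Likewise, on the eigenspace of $\Theta_2$ with eigenvalue $b_{I'}$, the operator
$\hbar P_1$ has rank one and trace $\tau_1$, and $U$ has eigenvalues $b_r$,
$r\in I'$. The operators $\Theta_2$ and
$$U-\hbar P_1=D_2-\hbar-\hbar(r_{12}+r_{32})$$
are triangular for $2\prec1\prec3$, so the latter has eigenvalues $b_r-\hbar$,
$r\in I'$, there.

The two eigenspaces intersect trivially unless $I'=I\cup p$, and then $U=b_p$ on
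their intersection. By Lemma \ref{le:Mellin},
$\langle I'|e_1C_1C_2^{-1}e_2|I\rangle$ is the product of $\langle I'|e|I\rangle$ and
$$\Gamma(1+\tau_1)\Gamma(1-\tau_2)
\prod_{r\in I'}\frac{\Gamma(1+b_{pr})}{\Gamma(1+b_{pr}+\hbar)}
\prod_{r\notin I}\frac{\Gamma(1+b_{pr})}{\Gamma(1+b_{pr}-\hbar)}$$
The two factors with $r=p$ contribute $1/\Gamma(1+\hbar)\Gamma(1-\hbar)$, and the
others are those of \eqref{eq:entries}.
\end{proof}

\subsection{The limit $x\to0$}\label{ss:zero}

\begin{lemma}\label{le:zero}
The function $x^{\tau_2-\tau_1}\cE(x)$ is holomorphic at $0$, with value $\gamma\,\se$.
\end{lemma}

\begin{proof}
On the segment $y_2=x\zeta$, $y_1=x(1-\zeta)$, the system \eqref{eq:sl3} reads
$$\frac{d\phi}{d\zeta}=\Bigl(xU-\frac{\hbar xP_2}{e^{x\zeta}-1}
+\frac{\hbar xP_1}{e^{x(1-\zeta)}-1}\Bigr)\phi$$
The coefficients are holomorphic in $x$ near $0$, and the residues at $\zeta=0,1$
are independent of $x$. Therefore
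$\varphi_1\varphi_2^{-1}=x^{\hbar P_1}\overline C(x)\,x^{-\hbar P_2}$, where the
regularised transport $\overline C(x)$ from $\zeta=0$ to $\zeta=1$ is holomorphic at
$x=0$. This gives $\cE=x^{\tau_1-\tau_2}e_1\overline C(x)e_2$.

Let $v\in V_-$ be the vector $v_j$ in a copy of $L_m$, so that $m-2j+1=k-l$. If
$j=0$, the line $\IC e_2v$ is stable under $P_1,P_2$ and killed by $e_1$, and there
is nothing to prove. Otherwise, put $\mu=(m-j+1)\hbar$ and $\nu=-j\hbar$. Then
$$\mu+\nu=\tau_1-\tau_2,\qquad\hbar^2fe\,v=-\mu\nu\,v$$
At $x=0$, the equation is $\phi'=\hbar(P_1/(1-\zeta)-P_2/\zeta)\phi$. It preserves
the span of $e_2v$ and $f_1ev$. For the solution $\phi\sim\zeta^{-\tau_2}e_2v$, write
$$e_1\phi=\zeta^{-\tau_2}(1-\zeta)^{-\tau_1}\chi_1\,ev,\qquad
\hbar f_2\phi=\zeta^{-\tau_2}(1-\zeta)^{-\tau_1}\chi_2\,v$$
Then $\chi_1$ is holomorphic at $0$, $\chi_1(0)=1$, and
$$\zeta\chi_1'=\tau_2\chi_1-\chi_2,\qquad(1-\zeta)\chi_2'=-\mu\nu\chi_1-\tau_1\chi_2$$
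With $\delta=\zeta\,d/d\zeta$, eliminating $\chi_2$ gives
$$\delta(\delta-\tau_2)\chi_1=\zeta(\delta-\tau_2-\mu)(\delta-\tau_2-\nu)\chi_1$$
Hence $\chi_1={}_2F_1(-\tau_2-\mu,-\tau_2-\nu;1-\tau_2;\zeta)$. By Gauss' summation
formula,
$$e_1\overline C(0)e_2v=\chi_1(1)\,ev
=\frac{\Gamma(1-\tau_2)\Gamma(1+\tau_1)}{\Gamma(1+\mu)\Gamma(1+\nu)}\,ev=\gamma\,\se v\qedhere$$
\end{proof}

Since $\se$ commutes with the Casimir operator $\kappa+h^2/2$, we have on $V_-$
$$\Psi\,C^{-1}\se\,C\,\Psi^{-1}=G\,x^{-\hbar\kappa/2}\se\,x^{\hbar\kappa/2}G^{-1}
=x^{\tau_1-\tau_2}G\se G^{-1}$$
As $\hbar$ is small, a flat section which is $x^{\tau_1-\tau_2}$ times a holomorphic
function is determined by its leading term. So this section is $\gamma^{-1}\cE$ by
Lemma \ref{le:zero}. By \eqref{eq:cE} and Lemma \ref{le:infinity},
$C^{-1}\se C=\X_0^+$ on $V(\ub)$.

\subsection{End of the proof of Theorem \ref{th:sl2}}\label{ss:endsl2}

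The Taylor coefficients in $t$ of $C$, $\X^+_0$ and $\se$ are given by elements of
$Y$ independent of the module. For $C$, this follows from \S\ref{ss:C}. For
$\X_0^+$, expanding $\log\xi(u+n/t)$ shows that $g^+(u)$ is a series in $t$ whose
coefficients are polynomials in $u$ and the $\xi_r$. For $\se$, the factor in
\eqref{eq:ef} is symmetric in $m-j+1$ and $-j$, whose sum and product are the
eigenvalues of $h+1$ and $-fe$ on $v_j$.

The coefficients of $C\X_0^+-\se C$ are thus elements of $Y$ which act by zero on
$V(\ub)$ for generic, and hence all, $\ub$. They vanish by Lemma \ref{le:separation}.

Finally, let $t\hbar\notin\IQ$. By Theorem \ref{ss:Gamma} and the proof of
Proposition \ref{pr:local}, $C\X_0^-C^{-1}-\sff$ commutes with $\se$. It has weight
$-2$, so it maps the lowest vector of a copy of $L_m$ to a vector of weight $-m-2$
killed by $\se^{m+1}$. Such a vector is zero. Since the lowest vectors generate the
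module under $\se$, it follows that $C\X_0^-C^{-1}=\sff$. \qed

\section{The monodromy for small $t$}\label{se:small}

\subsection{}

Let $\g$ be arbitrary again, and define $\rho\in\h$ by $\alpha_i(\rho)=d_i$,
$i\in\bfI$. The root vector $e_0$ is specified in the proof below, and does not
depend on $V$ or $t$.

\begin{theorem}\label{th:small}
Let $t$ be small and $q$ transcendental. The isomorphism
$$\Psi q^{\rho/2}:\sG(V_t)\longrightarrow\cS_t(V)$$
carries the action of the Chevalley generators to the operators $E_i,F_i,K_i$,
$i\in\hI$, of Section \ref{se:walls}.
\end{theorem}

Let $\varrho$ be the action of $U_q(L\g)$ on $\cS_t(V)$ transported from
$\sG(V_t)$. For $i\in\bfI$, apply Proposition \ref{pr:reduction}, and Theorem
\ref{th:sl2} for $Y_{d_i\hbar}(\fsl_2)$. They show that $\varrho(E_i)=E_i$ and
$\varrho(F_i)=F_i$.

\subsection{The affine node}\label{ss:node}

By Proposition \ref{pr:local} and (B1), conjugation by $\sM(T_j,\wts_j)$,
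$j\in\bfI$, implements $T_j$ in the representation $\varrho$. By
\eqref{eq:lattice}, \eqref{eq:shift} and (B3), conjugation by
$\sM(T_{\lambda_j},1)$ implements $T_{\lambda_j}$ up to a sign automorphism.

Let $\alpha_i$ be a long simple root. It is $W$--conjugate to $\alpha_0$, and some
coweight takes the value $1$ on it, so there is $y\in W^e$ with $y(a_i)=a_0$. Write
$T_y$ as a word in the $T_j,T_{\lambda_j}$, $j\in\bfI$, and their inverses. The
corresponding product of monodromy operators is $R=\sM(T_y,n)$, for some $n$ in the
group generated by the $\wts_j$, $j\in\bfI$. Conjugation by $R$ implements $T_y$ up to
a sign automorphism which depends only on the word. By (B2),
$$RE_iR^{-1}=\epsilon\,\varrho(E_0),\qquad RF_iR^{-1}=\epsilon\,\varrho(F_0)$$
for a sign $\epsilon$ independent of $V$ and $t$.

We choose $e_0=\epsilon\Ad(n)e_i$. Lemma \ref{le:transport} then gives
$RE_iR^{-1}=\epsilon E_0$ and $RF_iR^{-1}=\epsilon F_0$. Hence $\varrho(E_0)=E_0$ and
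$\varrho(F_0)=F_0$, which proves Theorem \ref{th:small}. \qed

\section{Resonances}\label{se:res}

\subsection{}

Both the series $G$ and the divided powers of $\se_i,\sff_i$ may have poles when
$t\hbar\in\IQ$. We show that these poles cancel.

\begin{theorem}\label{th:entire}
For any finite--dimensional $Y$--module $V$, $i\in\hI$ and $r\geq0$, the operators
$E_i^{(r)}$ and $F_i^{(r)}$ on $\cS_t(V)$ extend to entire functions of $t$.
\end{theorem}

The operator $R$ of \S\ref{ss:node} is entire and invertible, so we may assume that
$i\in\bfI$. Fix $i$, $r$ and $t_0\in\IC^\times$, and consider
$$X=G\,\se_i^{(r)}G^{-1}=\sum_{N\geq0}X_Na^N$$
Since $\kappa_i+d_ih_i^2/2$ commutes with $\se_i$, the value of $E_i^{(r)}$ at a
point near the wall is
\begin{equation}\label{eq:EX}
q_i^{r/2}\,X\,a^{t\hbar d_ir(h_i+r)}
\end{equation}

\subsection{}\label{ss:finite}

It is convenient to allow infinite--dimensional modules. Put
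$\fs=\fsl_2^{\alpha_i}$, and call a $Y$--module \emph{$\fs$--finite} if it is a sum
of finite--dimensional $\fs$--modules. The main example is
$$M_L=Y\otimes_{U\fs}L$$
where $L$ is a finite--dimensional irreducible $\fs$--module.

Let $\cK$ be the field of meromorphic functions of $t\in\IC$. Let $\cR$ be the ring
generated by the coordinates $z_j$, $j\neq i$, on the wall and the functions
$(1-e^{-\beta(p)})^{-1}$, $\beta\in\Phi_+\setminus\{\alpha_i\}$. The $A_k$ and
$B_k(\lambda)$, for $\lambda\in\ker\alpha_i$, lie in $Y\otimes\cR$.

On an $\fs$--finite module $M$, the operator $\kappa_i$ is diagonalisable, so
\eqref{eq:G} can be solved over $\cK$. Thus $G_N$ and $X_N$ are linear maps
$M\to M\otimes\cR\otimes\cK$, natural in $M$. The proof of \eqref{eq:tangent} still
applies. Since $B_0$ commutes with $\se_i$, it gives
\begin{equation}\label{eq:Xtangent}
\partial_\lambda X=t\,[B(\lambda),X],\qquad\lambda\in\ker\alpha_i
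\end{equation}

\begin{proposition}\label{pr:regular}
On every $\fs$--finite module, the $X_N$ have no pole at $t_0$.
\end{proposition}

By naturality, it suffices to prove this for the vectors
$X_N(1\otimes v)\in M_L\otimes\cR\otimes\cK$, with $v\in L$.

\subsection{Proof of Proposition \ref{pr:regular} for $\fsl_2$}\label{ss:regsl2}

Consider first $V(\ub)$, with $\ub$ such that none of the numbers
$$t_0(b_I-b_{I'})\quad(I\neq I'),\qquad t_0(b_{pp'}\pm\hbar)\quad(p\neq p')$$
is an integer. By \eqref{eq:H}, $\Psi$ is holomorphic and invertible near $t_0$. We
claim that $(\X_0^+)^{(r)}$ is holomorphic there too.

An entry of $(\X_0^+)^r$ from $I$ to $I'$ is a sum over the orderings
$(p_1,\ldots,p_r)$ of $I'\setminus I$. Each term is a product $m(p_1,\ldots,p_r)$ of
entries \eqref{eq:entries}, with $p_1$ added last, and is holomorphic at $t_0$.
Passing from $\X_0^+$ to $\X_k^+$ multiplies the entry \eqref{eq:entries} by
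$\zeta_p^k$, where $\zeta_p=e^{2\pi\ii tb_p}$. The relation
$$\X^+_{k+1}\X^+_l-q^2\X^+_l\X^+_{k+1}=q^2\X^+_k\X^+_{l+1}-\X^+_{l+1}\X^+_k$$
therefore gives
$$(\zeta_p-q^2\zeta_{p'})\,m(\ldots,p,p',\ldots)=(q^2\zeta_p-\zeta_{p'})\,m(\ldots,p',p,\ldots)$$
It follows that
$$m(p_1,\ldots,p_r)=c\prod_{j<j'}\frac{q\zeta_{p_j}-q^{-1}\zeta_{p_{j'}}}{\zeta_{p_j}-\zeta_{p_{j'}}}$$
where $c$ does not depend on the ordering. By our assumption on $\ub$, the product
is finite and nonzero at $t_0$, so $c$ is holomorphic there. The sum of these
products over all orderings is $[r]_q!$ \cite[III.1]{Ma}. The entry of
$(\X_0^+)^{(r)}$ is therefore $c$, which proves the claim.

By Theorem \ref{th:sl2} and analytic continuation in $t$,
$$X(a)=\Psi(a)\,(\X_0^+)^{(r)}\,\Psi(a)^{-1}a^{-t\hbar r(h+r)}$$
The right--hand side, continued along a small circle around $a=0$, is holomorphic
at $t_0$. By Cauchy's formula, so are the $X_N$ on $V(\ub)$.

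Now let $m\in M_L$ be a coefficient of the polar part of $X_N(1\otimes v)$ at $t_0$.
Any $\fs$--linear map $L\to(\IC^2)^{\otimes n}$ induces a $Y$--linear map
$M_L\to V(\ub)$. The image of $m$ is polynomial in $\ub$, and we have just shown
that it vanishes for $\ub$ in a dense set. By Lemma \ref{le:separation}, $m=0$. \qed

\subsection{Proof of Proposition \ref{pr:regular} in general}

We argue by induction on $N$. Suppose that $X_0,\ldots,X_{N-1}$ have no pole at
$t_0$ on any $\fs$--finite module, and that $m=X_N(1\otimes v)$ has one. Let
$m^\circ\in M_L\otimes\cR$ be the coefficient of its pole of highest order.

At $z=0$, the recursion \eqref{eq:G} is that of $Y_{d_i\hbar}(\fsl_2)$, acting on
$M_L$ by restriction. By \S\ref{ss:regsl2}, $m^\circ$ vanishes at $z=0$.

Let $\lambda=\sum_{j\neq i}\lambda_j$. Since $B_0(\lambda)$ commutes with $\fs$, it
acts on $M_L\otimes\cR$ by right as well as by left multiplication. The right action
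is $Y$--linear, so naturality gives $X_N(B_0(\lambda)\otimes v)=mB_0(\lambda)$. By
\eqref{eq:Xtangent} and the induction hypothesis,
$\partial_\lambda m-t[B_0(\lambda),m]$ has no pole at $t_0$. Therefore
$$\partial_\lambda m^\circ=t_0\,[B_0(\lambda),m^\circ]$$

Let $m_\beta z^\beta$ be a nonzero term of lowest degree in the Taylor series of
$m^\circ$ at $z=0$. Then $\beta\neq0$, so $\beta(\lambda)>0$. Since
$B_0(\lambda)=\theta(\lambda)$ at $z=0$,
$$t_0\,[\theta(\lambda),m_\beta]=-\beta(\lambda)\,m_\beta$$
This contradicts Lemma \ref{le:eigen}. \qed

\subsection{Proof of Theorem \ref{th:entire}}

Fix $p$ in the interior of the face $a_i=0$ of $\A$, and a small circle around
$t_0$ on which $G$ and $\se_i^{(r)}$ are holomorphic. For small $a$, the series
$\sum X_Na^N$ converges uniformly on that circle. By Proposition \ref{pr:regular} and
the maximum principle, it converges uniformly on the enclosed disc. By
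\eqref{eq:EX}, $E_i^{(r)}$ is then holomorphic at $t_0$, since parallel transport
within $\A$ is entire in $t$. The same holds for $F_i^{(r)}$, because
\eqref{eq:parity} gives
$$G\,\sff_i^{(r)}G^{-1}=(-1)^r\,\wts_i\,X(p,-a)\,\wts_i^{-1}$$
Finally, all these operators are holomorphic at $t=0$ by construction. \qed

\subsection{Proof of (1) and (2) of Theorem \ref{th:main}}

By Theorem \ref{th:small} and analytic continuation, the operators $E_i,F_i,K_i$
define a homomorphism $\mathbf U\to\End(V)\otimes\cK$. By Theorem \ref{th:entire}, it
maps the integral form to entire functions. Evaluating at $t=1$ gives an action of
$U_q(L\g)$ on $\cS(V)$, natural in $V$. Evaluation at a point of $\A$ identifies
$\cS(V)$ with $V$ as a weight--graded vector space, whence (1).

Both sides of $\sM(T_i,\wts_i)=\overline S_i$ are entire in $t$, and they agree when
$t\hbar\notin\IQ$ by Proposition \ref{pr:local}. This proves (2). \qed

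\subsection{Proof of (3) of Theorem \ref{th:main}}

Let $\hbar\notin\IQ$ and let $V$ be non--congruent. It suffices to show that $\Psi$
has no pole at $t=1$. Indeed, by Theorem \ref{th:small} and analytic continuation,
$\Psi q^{\rho/2}$ intertwines the actions of the loop generators on $\sG(V_t)$ and
$\cS_t(V)$, and both actions are holomorphic at $t=1$. Note that the operators on
the left of \eqref{eq:H} need not be invertible at $t=1$.

Decompose $V=\bigoplus_\chi V_\chi$ into joint generalised eigenspaces of the
$\xi_i(u)$, with eigenvalues $\chi=(\chi_i(u))$ and projections $\Pi_\chi$. The span
of the $x^\pm_{j,r}$ in $\End(V)$ carries the shift
$\sigma=\pm\ad\theta(\lambda_j)$, whose eigenvalues lie in $\Sigma_j$. By
\cite[\S2]{GTL1}, $\Ad\xi_i(u)$ acts on this span as
$\mathsf A_{j,\sigma,i}(u)^{\pm1}$, where
$$\mathsf A_{j,b,i}(u)=\frac{u-b+\hbar d_ia_{ij}/2}{u-b-\hbar d_ia_{ij}/2}$$
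Replacing $V$ by a direct summand, we may therefore assume that any two eigenvalues
$\chi,\chi'$ satisfy
$$\chi_i/\chi_i'=\prod_j\prod_{b\in\Sigma_j}\mathsf A_{j,b,i}^{\,n_{j,b}}$$
for some integers $n_{j,b}$.

We claim that, at $t=1$, the $K_i(z)$ separate the spaces $V_\chi$. The divisor of
the eigenvalue of $K_i(z)$ on $V_\chi$ is the image in $\IC/\IZ$ of the divisor of
$\chi_i$. Let $\mathsf D_j$ be the image of $\sum_bn_{j,b}[b]$, and let $\mathsf T$ be
the translation by $\hbar/2$. If $\chi$ and $\chi'$ give the same eigenvalues, then
$$\sum_j(\mathsf T^{d_ia_{ij}}-\mathsf T^{-d_ia_{ij}})\,\mathsf D_j=0\qquad\text{for all }i$$
The determinant of this system is a nonzero Laurent polynomial in $\mathsf T$,
because the Cartan matrix is invertible. Since $\hbar\notin\IQ$, divisors on
$\IC/\IZ$ form a free $\IZ[\mathsf T^{\pm1}]$--module, so all $\mathsf D_j$ vanish. By
non--congruence, all $n_{j,b}$ vanish, and $\chi=\chi'$.

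Choose a linear combination $Z$ of the $K_i$ and the $[\X^+_{i,k},\X^-_{i,0}]$ which
has distinct eigenvalues on the $V_\chi$ at $t=1$. For $t$ near $1$, the $\Pi_\chi$
are its spectral projections. The operator $\Psi Z\Psi^{-1}$ is the action of the
same element on $\cS_t(V)$, and is therefore entire. Its spectral projections
$$\Psi\,\Pi_\chi\Psi^{-1}=\cH\,\Pi_\chi\cH^{-1}$$
are then holomorphic at $t=1$. By Cauchy's formula, so are their Taylor coefficients
in $z$.

We now show by induction on $\beta$ that $\cH_\beta$ has no pole at $t=1$. The
coefficient of $z^\beta$ in $\cH\Pi_\chi\cH^{-1}$ is $[\cH_\beta,\Pi_\chi]$ plus terms
in the $\cH_{\beta'}$ with $\beta'<\beta$. So the off--diagonal blocks of $\cH_\beta$
have no pole. On a diagonal block $\End(V_\chi)$, the operator $\ad\theta(\rho^\vee)$
is nilpotent, so \eqref{eq:H} shows that this block has no pole either. By the
maximum principle, $\cH$ is holomorphic at $t=1$. Since $\cH(0)=1$, the resulting
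solution is invertible. \qed

\section{The formal and rational cases}\label{se:cor}

\subsection{Formal $\hbar$}

The conjecture of \cite{TL1} is phrased over $\IC[[\hbar]]$. Let $\mathbf Y$ be the
Yangian over $\IC[\hbar]$, graded by $\deg\hbar=1$. Let $U_\hbar(L\g)$ be the
$\hbar$--adic quantum loop algebra, with $q=e^{\pi\ii\hbar}$.

\begin{corollary}
Let $V$ be a $\mathbf Y$--module which is free of finite rank over $\IC[[\hbar]]$.
Then $U_\hbar(L\g)$ acts naturally on $\cS(V)$, and the monodromy of $\nabla$ is the
quantum Weyl group action.
\end{corollary}

\begin{proof}
On $V/\hbar^NV$, no value of $t$ is resonant and $\se_i,\sff_i$ are polynomials in
$t\hbar$. So $E_i,F_i$ are defined and entire in $t$, and the proof of Proposition
\ref{pr:local} applies. It remains to check the relations of $U_\hbar(L\g)$.

The form $\omega$ is homogeneous of degree one. Thus the coefficient of $t^d$ in
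$G$, in parallel transport, in $\se_i,\sff_i$, and hence in $E_i,F_i$, is given by an
element of $\mathbf Y$ of degree $d$ which is independent of the module. Each
relation therefore yields a sequence of homogeneous elements of $\mathbf Y$. By
Theorem \ref{th:small}, they act by zero on all finite--dimensional modules over
$Y_1(\g)$. These modules separate the elements of the Yangian, by a result of
Drinfeld \cite[App. A]{GTL1}, so the relations hold.
\end{proof}

\subsection{The rational Casimir connection}

Put $\omega_0=-\frac\hbar2\sum_{\alpha\in\Phi_+}\kappa_\alpha\,d\alpha/\alpha$, and let
$U_q\g$ be the specialisation of Lusztig's integral form for $\g$.

\begin{corollary}
Let $V$ be a finite--dimensional $\g$--module, $\hbar\in\IC^\times$ and
$q=e^{\pi\ii\hbar}$. Then $U_q\g$ acts naturally on the flat sections of
$d-\omega_0$ on the chamber containing $\A$, and the monodromy is the quantum Weyl
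group action of the braid group of $W$.
\end{corollary}

\begin{proof}
The constructions of Section \ref{se:walls} apply to $d-t\omega_0$. They give
operators $E_i^0,F_i^0$, $i\in\bfI$, in the image of $U\g$, which satisfy
Proposition \ref{pr:local}. We need to check that these satisfy the relations of
$U_q\g$ and have entire divided powers. Every irreducible $\g$--module is a summand
of a finite--dimensional $Y$--module, so we may assume that $V$ is a $Y$--module.

The pull--back of $\omega$ by $x\mapsto\epsilon x$ tends to $\omega_0$ as
$\epsilon\to0^+$. Let $E_i^\epsilon,F_i^\epsilon$ be the operators attached to it,
viewed as flat sections of $\End(V)$. By \eqref{eq:EX} and its analogue for $F_i$,
$$E_i^\epsilon(x)=Q^{-1}E_i(\epsilon x)Q,\qquad F_i^\epsilon(x)=Q^{-1}F_i(\epsilon x)Q$$
where $Q$ acts on the weight space $\mu$ by $\epsilon^{t\hbar(\mu,\mu)/2}$. So they
satisfy the relations and have entire divided powers. These divided powers converge
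to those of $E_i^0,F_i^0$, locally uniformly for $t$ off a discrete set. By the
maximum principle, they converge locally uniformly on $\IC$, and the result follows.
\end{proof}

\section{Appendix: induced modules over the Yangian}\label{se:app}

\subsection{}

We keep the notation of \S\ref{ss:finite}. By the PBW theorem, $Y$ is a free right
$U\fs$--module, and the filtration of $Y$ induces one on $M_L$ with
$$\gr M_L=U(\g[s])\otimes_{U\fs}L$$

\subsection{}

The first lemma refines, for $\fsl_2$, the result of Drinfeld quoted above.

\begin{lemma}\label{le:separation}
Let $\g=\fsl_2$. Every nonzero element of $M_L$ has a nonzero image under some
$Y$--linear map $M_L\to V(\ub)$. In particular, an element of $Y$ which acts by zero
on all $V(\ub)$ is zero.
\end{lemma}

\begin{proof}
Let $m\in M_L$ have filtration degree $d$ and nonzero symbol
$\overline m\in U(s\g[s])\otimes L$. Given a $\g$--linear map
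$\phi:L\to(\IC^2)^{\otimes n}$, the image of $m$ in $V(\ub)$ is a polynomial in $\ub$
of degree at most $d$. Its component of degree $d$ is the image of $\overline m$ in
the corresponding tensor product of evaluation modules over $\g[s]$. We show that
this can be made nonzero.

Let $k$ be the PBW degree of $\overline m$, and $m_k\in S^k(s\g[s])\otimes L$ its
leading term. Let $\varpi\in\IC^2\otimes\IC^2$ be a nonzero invariant vector, and
$\phi'$ an embedding of $L$ into a tensor power of $\IC^2$. Take
$$\phi(v)=\varpi^{\otimes k}\otimes\phi'(v),\qquad
\ub=(c_1,0,c_2,0,\ldots,c_k,0,0,\ldots,0)$$
In the image of $\overline m$, the monomials divisible by $c_1\cdots c_k$ come only
from $m_k$. Their sum is obtained by symmetrising $m_k$ into
$\bigotimes_{j=1}^kc_j\g[c_j]\otimes L$, then applying $x\mapsto(x\otimes1)\varpi$ to
each factor $\g$, and $\phi'$ to $L$. All these maps are injective, which proves the
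first claim.

The second follows since $Y$ is free over $U\g$, and the modules $L$ separate the
elements of $U\g$.
\end{proof}

\subsection{}

Let now $\g$ be of rank at least two, and $\lambda=\sum_{j\neq i}\lambda_j$. Since
$\theta(\lambda)$ commutes with $\fs$, the formula
$D(y\otimes v)=[\theta(\lambda),y]\otimes v$ defines an operator on $M_L$.

\begin{lemma}\label{le:eigen}
The operator $D$ has no nonzero eigenvalue.
\end{lemma}

\begin{proof}
Let $\mathfrak l=\h+\fs$, and let $\mathfrak m$ be the sum of the root spaces not
contained in $\mathfrak l$. Symmetrisation gives an isomorphism
$$\gr M_L\cong S(\mathfrak m[s])\otimes\bigl(U(\mathfrak l[s])\otimes_{U\fs}L\bigr)$$
The operator $D$ raises the filtration degree by at most one. Its symbol
$\overline D=\ad(\lambda\otimes s)$ acts on the first factor only.

Embed $S^k(\mathfrak m[s])$ into $\mathfrak m^{\otimes k}[s_1,\ldots,s_k]$. On the
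component of root type $(\beta_1,\ldots,\beta_k)$, $\overline D$ is multiplication by
$\sum_j\beta_j(\lambda)s_j$. Since $\beta(\lambda)\neq0$ for every root of
$\mathfrak m$, $\overline D$ is injective on the summands with $k>0$.

Let $M^0\subset M_L$ be generated from $1\otimes L$ by the $\xi_{j,r}$, $j\in\bfI$,
and the $x^\pm_{i,r}$. By \eqref{eq:theta}, $D$ vanishes on $M^0$. So $\gr M^0$ is
contained in $\ker\overline D$, which is the summand with $k=0$. It clearly contains
that summand, and hence equals it. Thus $\overline D$ is injective on
$\gr(M_L/M^0)$, and $D-c$ is injective on $M_L/M^0$ for every $c\in\IC$. An
eigenvector of $D$ therefore lies in $M^0$, where $D=0$.
\end{proof}

\end{document}
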